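\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{propconstr}[subsection]{Proposition-Construction}
\newtheorem*{conj}{Conjecture}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\wt}{\widetilde}
\nc{\BC}{\mathbb C}\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}\nc{\BV}{\mathbb V}
\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CL}{\mathcal L}\nc{\CO}{\mathcal O}\nc{\CR}{\mathcal R}\nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W}\nc{\D}{\mathcal D}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fz}{\mathfrak z}\nc{\fd}{\mathfrak d}
\nc{\fs}{\mathfrak s}\nc{\ft}{\mathfrak t}\nc{\fv}{\mathfrak v}
\nc{\osp}{\mathfrak{osp}}
\nc{\cg}{\check{\mathfrak g}}\nc{\cG}{\check G}\nc{\hg}{\widehat{\mathfrak g}}
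\nc{\bz}{\overline{\mathfrak z}}
\nc{\sa}{\mathsf a}\nc{\sg}{\mathsf g}\nc{\sh}{\mathsf h}
\nc{\eps}{\epsilon}\nc{\la}{\lambda}
\nc{\crit}{{\on{crit}}}
\nc{\KM}{\hg_\crit\text{-mod}}
\nc{\ppart}{(\!(t)\!)}
\nc{\Hom}{\on{Hom}}\nc{\gr}{\on{gr}}\nc{\ad}{\on{ad}}

\begin{document}

\title[Opers and local systems]{Opers and local systems: descent for
affine Kac-Moody algebras at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

This article proves two statements, one about categories and one about
vertex algebras. The first is the conjecture of Frenkel and Gaitsgory
that the category of modules over an affine Kac-Moody algebra at the
critical level, with a given central character, depends only on the
local system underlying that character. The second, which implies the
first, is that the critical vertex algebra itself depends only on this
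local system, once it is tensored with a suitable lattice vertex
algebra. We prove both for all simple Lie algebras other than $F_4$ and
$G_2$, with no restriction on the singularity of the local system.

\ssec{}

Let $\fg$ be a simple Lie algebra over $\BC$, let $G$ be its adjoint
group, and let $\cG$ be the (simply-connected) Langlands dual group.
The local geometric Langlands correspondence of \cite{FG2} should
attach to every de Rham $\cG$-local system $\sigma$ on the punctured
disc $\D^\times$ an abelian category $\CC_\sigma$ acted on by $G\ppart$.

The candidate for $\CC_\sigma$ comes from the critical level. By the
theorem of Feigin and Frenkel \cite{FF}, the central characters of
$\hg_\crit$ are the $\cg$-opers on $\D^\times$. An oper $\chi$ has an
underlying local system $\sigma(\chi)$, and the proposal of \cite{FG2}
is that $\CC_{\sigma(\chi)}$ is the category $\KM_\chi$ of discrete
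modules with central character $\chi$.

However, the opers with a given underlying local system form an
infinite-dimensional family, which is in general disconnected. The
proposal is therefore consistent only if the following holds (see the
introductions to \cite{FG2} and \cite{FG3}).

\begin{conj}[Frenkel--Gaitsgory]
An isomorphism $\sigma(\chi_1)\simeq\sigma(\chi_2)$ gives rise to a
$G\ppart$-equivariant equivalence $\KM_{\chi_1}\simeq\KM_{\chi_2}$.
\end{conj}

Our main result, Theorem~\ref{main}, is that this conjecture holds for
$\fg$ of type $A$, $B$, $C$, $D$ or $E$. The opers may be irregular, and
they may vary in a family over an arbitrary base. The equivalences are
compatible with composition, so that the category $\KM$ descends from
the ind-scheme of opers to the stack of local systems. We do not know
how to treat $F_4$ and $G_2$; the missing step is described at the end
of Sect.~\ref{sect lift}.

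\ssec{}

Let us recall what was known. The infinitesimal form of the conjecture
is an action of the Lie algebroid of $1$-forms on opers, obtained by
deforming the level; see \cite{FG1,FG2}. For opers that are regular on
the disc, the conjecture is a consequence of the localization theorem
of Raskin and Yang \cite{RY}, proved earlier in rank one in \cite{R}.
The $G[[t]]$-integrable modules were described in \cite{FG4}, and the
Iwahori-monodromic modules over nilpotent opers in \cite{FG5}. The
eigen-property proved in \cite{FG3} shows that convolution with central
sheaves acts on Iwahori-integrable modules through the local system
$\sigma(\chi)$. For irregular opers, the depth of the category was
compared with the slope of the local system in \cite{CK} and \cite{Y}.

\ssec{}

Our proof does not analyze individual modules. Let $\BV$ be the
critical vacuum vertex algebra, and let $\BV_\chi$ be its reduction at
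$\chi$, which is a vertex algebra on $\D^\times$. Let $\CF$ be the
vertex algebra of a suitable even unimodular lattice, containing $\hg$
at level one. Tensoring with $\CF$ does not change the category of
modules. We construct a vertex algebra $A$ with an action of $\cG$, and
isomorphisms
\begin{equation} \label{main formula}
\BV_\chi\otimes\CF\simeq A_{\sigma(\chi)},
\end{equation}
where $A_\sigma$ is the twist of $A$ by the local system $\sigma$. The
right-hand side does not involve the oper structure, so we can take for
$\CC_\sigma$ the category of $A_\sigma$-modules. The diagonal copy of
$\hg$ on the left lies in $A^{\cG}$, and this accounts for the
$G\ppart$-equivariance.

The reason for \eqref{main formula} is as follows. The center of $\BV$
does not survive a deformation of the level. Inside $\BV\otimes\CF$,
however, it deforms to a subalgebra that commutes with the diagonal
currents. As a result, the infinitesimal gauge transformations of opers
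act on $\BV\otimes\CF$, and not merely up to inner derivations. We show
that this action is locally finite, and then integrate it.

\ssec{}

For simply-laced $\fg$ the deformed subalgebra is the coset of Goddard,
Kent and Olive \cite{GKO}, which was identified with a $W$-algebra at
generic level by Arakawa, Creutzig and Linshaw \cite{ACL}. The idea that
degenerations of such vertex algebras should carry an action of $\cG$,
and can be coupled to connections, is due to Creutzig and Gaiotto
\cite{CG} and Frenkel and Gaiotto \cite{FGa}. It was developed by Feigin
and Lentner \cite{FL}, who study the same coset as the level tends to
infinity.

For related orthosymplectic cosets at generic level see \cite{CL,CGL}.
Our use of additional fermions in type $B$ is modeled on a rank one
construction discussed in \cite{BBFLT}. The proofs below do not depend
on the results of these papers.

\ssec{}

The paper has two parts. Part I contains the general argument. In
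Sect.~\ref{sect state} we state Theorem~\ref{main} and the universal
form of \eqref{main formula}, Theorem~\ref{main vertex}. In
Sect.~\ref{sect deduce} we deduce the former from the latter.
Sect.~\ref{sect ham} gives a criterion for descent. In
Sect.~\ref{sect lift} we reduce Theorem~\ref{main vertex} to the
construction of a suitable deformation of the center, and carry out this
construction for simply-laced $\fg$.

Part II constructs the deformation in type $C$ (Sect.~\ref{sect C}) and
in type $B$ (Sect.~\ref{sect B}).

\vspace*{8mm}

\centerline{\bf {\large Part I: Descent and the simply-laced case}}

\section{Categories at the critical level} \label{sect state}

\ssec{Recollections} \label{recol}

We use the standard notation for vertex algebras \cite{K}. Thus $T$ is
the translation operator, $T^{(j)}=T^j/j!$, $ab=a_{(-1)}b$, and
$[a_\la b]=\sum_{n\geq0}\la^na_{(n)}b/n!$. Modules are not assumed to be
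graded. A commutative vertex algebra is a differential algebra. A vertex
algebra {\it over} a differential algebra $K$ is one equipped with a
homomorphism from $K$ to its center.

Let $\fh\subset\fg$ be a Cartan subalgebra, of dimension $\ell$. Levels
are written as multiples of the form for which long roots have square
length $2$, so the critical level is $-h^\vee$. Let $\BV_\eps$ be the
vacuum vertex algebra of level $-h^\vee+\eps$ over $\BC[[\eps]]$, let
$\BV=\BV_\eps/\eps$, and let $\fz$ be the center of $\BV$. It is a
Poisson vertex algebra under
$$\{z_\la w\}=\eps^{-1}[\hat z_\la\hat w]\bmod\eps,$$
where $\hat z,\hat w\in\BV_\eps$ are any lifts of $z,w$.

Fix a principal triple $(p_{-1},2\check\rho,p_1)$ in $\cg$, and a basis
$p_1,\dots,p_\ell$ of $\fv=\ker(\ad p_1)$ with $[\check\rho,p_i]=d_ip_i$.
The Feigin--Frenkel theorem (\cite{FF}; see \cite{F}, Ch.~8) identifies
$\fz$, as a graded Poisson vertex algebra, with the classical
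$W$-algebra of $\cg$. Thus $\fz$ is the free differential algebra on
elements $v_i$ of weight $d_i+1$, the coefficients of the universal oper
$$\partial+\sa,\qquad \sa=p_{-1}+\sum_i v_ip_i,$$
and its bracket is that of Drinfeld and Sokolov. We write this bracket
out in \eqref{DS}.

\ssec{Opers and local systems} \label{opers}

Let $R$ be a commutative $\BC$-algebra, and put $K=R\ppart$, with the
derivation $\partial_t$. A {\it local system over $R$} is a
$\cG$-torsor $\sigma$ on $\on{Spec}K$ with a connection along $t$. Its
ring of functions $\CO_\sigma$ is a differential $K$-algebra with an
action of $\cG$.

An {\it oper over $R$} is a homomorphism of differential algebras
$\chi:\fz\to K$. Its local system $\sigma(\chi)$ is the trivial torsor
with the connection $\partial_t+\chi(\sa)$. The universal example is
$$\CO=\fz\otimes\BC[\cG],\qquad T\sg=-\sa\,\sg,$$
where $\sg$ is the tautological point of $\cG$, written in a faithful
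representation. The group $\cG$ acts on $\CO$ by right translations, and
$\CO_{\sigma(\chi)}=\CO\otimes_\fz K$.

The category $\KM_\chi$ consists of $R$-modules with an $R$-linear
discrete action of $\hg_\crit$, such that the field $Y(z,t)$ acts as
$\chi(z)$ for every $z\in\fz$.

If $g$ is an isomorphism of algebras, we write $g_*$ for the transport
of modules along $g$. In particular, each $g\in G(K)$ acts on
$\KM_\chi$ by a functor $g_*$. If $g=1+\delta x$, where $\delta\in R$,
$\delta^2=0$ and $x\in\fg\ppart$, then the operator $1+\delta x$ is an
isomorphism $g_*N\to N$. This is the Harish-Chandra action of
\cite{FG2}.

We call a functor $F$ between two such categories
{\it $G\ppart$-equivariant} if it is defined after every base change
$R\to R'$, compatibly, and is equipped with isomorphisms
$\theta_g:Fg_*\simeq g_*F$ for $g\in G(R'\ppart)$. These must respect
products, base change, and the isomorphisms $1+\delta x$.

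\ssec{Statement of the main theorem}

From now on $\fg$ is not of type $F_4$ or $G_2$.

\begin{thm} \label{main}
Let $\chi_1,\chi_2$ be opers over $R$. Every isomorphism of local
systems $\gamma:\sigma(\chi_1)\to\sigma(\chi_2)$ gives rise to an
$R$-linear $G\ppart$-equivariant equivalence
$$F_\gamma:\KM_{\chi_1}\overset{\sim}\longrightarrow\KM_{\chi_2}.$$
There are isomorphisms $F_{\gamma'\gamma}\simeq F_{\gamma'}F_\gamma$,
satisfying the associativity constraint.
\end{thm}

In particular, the automorphisms of $\sigma(\chi)$ act on $\KM_\chi$. By
\cite{RY}, for an oper $\chi$ over $\BC$ that is regular on the disc,
$\KM_\chi$ is equivalent to the category of Hecke eigen-D-modules on the
affine Grassmannian. Hence:

\begin{cor}
The same description of $\KM_\chi$ holds for every oper $\chi$ over
$\BC$ whose local system is trivial.
\end{cor}

\ssec{The lattice vertex algebra} \label{lattice}

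Let $Q$ be the root lattice of $\fg$ if $\fg$ is simply-laced, and the
lattice $D_{2n}$ if $\fg$ is of type $B_n$ or $C_n$. The lattice vertex
algebra $V_Q$ contains currents of $\fg$ of level one. In the
simply-laced case this is the Frenkel--Kac construction. In the other
cases we use the embeddings $\fg\subset\mathfrak{so}_{4n}$ given by
$\BC^{2n+1}\oplus\BC^{2n-1}$ and by $\BC^{2n}\oplus(\BC^{2n})^*$,
respectively.

Choose a positive definite even unimodular lattice $\Lambda$ containing
$Q$ as a primitive sublattice. One can take $E_8$ in type $E$, and
$D_{8m}^+$ with $m$ large otherwise. Put $Q'=Q^\perp$ and
$\CF=V_\Lambda$. Then
\begin{equation} \label{sectors}
\CF=\bigoplus_{b\in Q^*/Q}L_b\otimes L'_b,
\end{equation}
where $L_b$ and $L'_b$ run without repetition over the simple modules of
$V_Q$ and $V_{Q'}$. By \cite{DLM}, every module over the vertex algebra
of a positive definite even lattice is a direct sum of the standard
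simple modules. In particular, every $\CF$-module is a direct sum of
copies of $\CF$.

The {\it diagonal currents} in $\BV\otimes\CF$ are the sums of the
currents of $\fg$ in the two factors. The action of $\fg[t]$ on a tensor
product will always be the diagonal one.

\begin{thm} \label{main vertex}
There exist a vertex algebra $A$, with an algebraic action of $\cG$ by
automorphisms, and an isomorphism of vertex algebras over $\fz$
$$\BV\otimes\CF\simeq(A\otimes\CO)^{\cG},$$
which takes the diagonal currents and $V_{Q'}$ into $A^{\cG}\otimes1$.
\end{thm}

\section{Proof of Theorem \ref{main}} \label{sect deduce}

In this section we assume Theorem~\ref{main vertex}.

\ssec{Construction of the equivalences}

By a module over a vertex algebra over $K=R\ppart$ we mean a module on
which each $f\in K$ acts by the field $f(t)$, for the induced $R$-module
structure. For a local system $\sigma$ over $R$, set
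$$A_\sigma=(A\otimes\CO_\sigma)^{\cG},$$
and let $\CC_\sigma$ be the category of $A_\sigma$-modules. These
definitions are functorial in $\sigma$ and compatible with base change.

For an oper $\chi$, set $\BV_\chi=\BV\otimes_\fz K$. Its category of
modules is $\KM_\chi$. Since $\cG$ is reductive, taking invariants
commutes with $-\otimes_\fz K$. Theorem~\ref{main vertex} therefore
gives the isomorphism \eqref{main formula}, and we obtain a functor
$$\Phi_\chi:\KM_\chi\to\CC_{\sigma(\chi)},\qquad N\mapsto N\otimes\CF.$$

This functor is an equivalence. Indeed, by Sect.~\ref{lattice} every
$\BV_\chi\otimes\CF$-module $M$ equals $\Hom_\CF(\CF,M)\otimes\CF$.
Evaluation at the vacuum identifies the first factor with a
$\BV_\chi$-submodule of $M$.

An isomorphism $\gamma:\sigma(\chi_1)\to\sigma(\chi_2)$ induces an
isomorphism of vertex algebras over $K$
\begin{equation} \label{gamma}
\gamma:\BV_{\chi_1}\otimes\CF\to\BV_{\chi_2}\otimes\CF,
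\end{equation}
which is the identity on the diagonal currents and on $V_{Q'}$. We set
$F_\gamma=\Phi_{\chi_2}^{-1}\circ\gamma_*\circ\Phi_{\chi_1}$. This is an
$R$-linear equivalence, compatible with base change and with
composition. It remains to make it equivariant.

\ssec{An auxiliary group}

The adjoint group need not act on $\CF$, so we first enlarge it. Let
$G_{sc}$ be the simply-connected cover of $G$, with center $Z$. The torus
$H'=\Hom(\Lambda/Q,\mathbb G_m)$ acts on $\CF$, and its currents lie in
$V_{Q'}$. The group $Z$ acts trivially on $V_Q\otimes V_{Q'}$. Hence it
acts on \eqref{sectors} by characters of $\Lambda/(Q\oplus Q')$, that is,
through a homomorphism $Z\to H'$. Let $\wt G$ be the quotient of
$G_{sc}\times H'$ by the antidiagonal copy of $Z$. It acts on $\CF$, and
it is a central extension of $G$ by $H'$.

The non-negative modes of the currents integrate to actions of
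$\wt G[[u]]$ on $\BV$ and on $\CF$. These satisfy
$k\,Y(a,w)\,k^{-1}=Y(k(u+w)a,w)$. It follows that for $g\in\wt G(K)$ the
Taylor series $g(t+u)$ acts on $\BV_\chi$ and on $K\otimes\CF$ by
automorphisms of vertex algebras over $K$ (compare \cite{FG3},
Sect.~4.1). On $\BV_\chi$-modules this gives the action described in
Sect.~\ref{opers}.

The map \eqref{gamma} is $K$-linear and fixes the diagonal currents of
$\on{Lie}\wt G$. Since $\wt G[[u]]$ is connected, \eqref{gamma} commutes
with the diagonal action of $\wt G(K)$.

\ssec{Equivariance}

For $g\in\wt G(K)$, the description of $\CF$-modules gives an $R$-module
$\CL_g$ and a canonical isomorphism
$$u_g:g_*(R\otimes\CF)\simeq\CL_g\otimes\CF.$$
Composing these we get $\CL_{gg'}\simeq\CL_g\otimes_R\CL_{g'}$, so
$\CL_g$ is invertible. For $N\in\KM_\chi$ we obtain
$$1\otimes u_g:\ g_*\Phi_\chi(N)\simeq\CL_g\otimes_R\Phi_\chi(g_*N).$$
Since $\gamma_*g_*=g_*\gamma_*$, we have
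$$\CL_g\otimes_R\Phi_{\chi_2}(F_\gamma g_*N)\simeq
g_*\gamma_*\Phi_{\chi_1}(N)\simeq
\CL_g\otimes_R\Phi_{\chi_2}(g_*F_\gamma N).$$
Cancelling $\CL_g$ and $\Phi_{\chi_2}$ gives
$\theta_g:F_\gamma g_*\simeq g_*F_\gamma$. By construction these
isomorphisms respect products and base change.

Let us identify the $R$-modules $N\otimes\CF$ and $F_\gamma(N)\otimes\CF$,
and call the result $M$. The two descriptions of $M$ give the same
action of the diagonal currents and of $V_{Q'}$.

Suppose $g=1+\delta x$. We can trivialize $\CL_g$ so that
$u_g=1+\delta x$. The compatibility of $\theta_g$ with the operators
$1+\delta x$ on $N$ and $F_\gamma(N)$ then says that the two diagonal
actions of $x$ on $M$ agree, which is the case.

Suppose $g\in H'(K)$. Then $g$ acts trivially on $\BV_\chi$ and on
$K\otimes V_Q$. Thus $u_g$ commutes with $V_Q$, and in terms of
\eqref{sectors} it has the form $\bigoplus_b1\otimes u_{g,b}$. Write
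$M=\bigoplus_bM_b\otimes L'_b$ as a $V_{Q'}$-module. In either
description of $M$, the map $1\otimes u_g$ equals
$\bigoplus_b1_{M_b}\otimes u_{g,b}$. Hence $\theta_g$ is the identity.

So $\theta_g$ depends only on the image of $g$ in $G(K)$. Finally, every
point of $G\ppart$ lifts to $\wt G\ppart$ locally in the \'etale topology
of $\on{Spec}R$. Indeed, $G\ppart$ is covered by translates of the big
cell by $\BC$-points. The $\BC$-points lift by Hilbert's Theorem 90. The
points of $G[t^{-1}]$ equal to $1$ at infinity lift to $G_{sc}$, and the
points of $G[[t]]$ do so \'etale locally. By descent of morphisms of
modules, $\theta_g$ is defined for all points of $G\ppart$. This proves
Theorem~\ref{main}. \qed

\section{Hamiltonian structures} \label{sect ham}

In this section we give a criterion for a vertex algebra over $\fz$ to be
of the form $(A\otimes\CO)^{\cG}$. It rests on the relation between the
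Poisson bracket of $\fz$ and gauge transformations (compare \cite{BD}
and \cite{FG2}, Sect.~4).

\ssec{The definition}

A {\it conformal derivation} of a vertex algebra $\CB$ is a linear map
$D_\la=\sum_{n\geq0}\la^nD_n/n!$ from $\CB$ to $\CB[\la]$, such that
$$D_\la T=(T+\la)D_\la,\qquad
[D_m,b_{(n)}]=\sum_j\binom mj(D_jb)_{(m+n-j)}.$$
Its kernel is a vertex subalgebra.

Let $\CB$ be a vertex algebra over $\fz$. A {\it Hamiltonian structure}
on $\CB$ is a linear map $z\mapsto D^z_\la$ from $\fz$ to conformal
derivations of $\CB$, such that for $z,w\in\fz$:

\smallskip

\noindent(H1) $D^z_\la w=\{z_\la w\}$;

\smallskip

\noindent(H2) $D^{Tz}_\la=-\la D^z_\la$ and
$D^{zw}_n=\sum_{j\geq0}\bigl((T^{(j)}z)D^w_{n+j}+(T^{(j)}w)D^z_{n+j}\bigr)$;

\smallskip

\noindent(H3) $[D^z_\la,D^w_\mu]=D^{\{z_\la w\}}_{\la+\mu}$.

\smallskip

A $\fz$-submodule of $\CB$ is {\it stable} if it is preserved by all
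$D^z_n$. It is {\it locally finite} if it is a sum of stable submodules
of finite rank.

\begin{thm} \label{descent}
Let $\CB$ be a vertex algebra over $\fz$ with a Hamiltonian structure.
Assume that $\CB$ is locally finite. Assume also that, as a
$\fz$-module, it has a $\BQ$-grading bounded below, for which
$D^{v_i}_n$ has degree $d_i-n$.

Then there exist a vertex algebra $A$ with an algebraic action of $\cG$
and an isomorphism $\CB\simeq(A\otimes\CO)^{\cG}$ over $\fz$. It takes the
elements killed by all $D^z_n$ into $A^{\cG}\otimes1$.
\end{thm}

The proof occupies the rest of this section. Let $(\ ,\ )$ be a
non-degenerate invariant form on $\cg$.

\begin{lem} \label{gauge}
Let $K$ be a differential algebra, $a\in p_{-1}+\fv\otimes K$, and $N$ a
$K$-module with a compatible derivation $\partial$. Then
$X\mapsto((X,p_i))_i$ is a bijection
$$\{X\in\cg\otimes N\mid\partial X+[a,X]\in\fv\otimes N\}
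\overset{\sim}\longrightarrow N^\ell.$$
\end{lem}

\begin{proof}
Consider the map $\cg\otimes N\to N^\ell\oplus(\cg/\fv)\otimes N$ with
components $(X,p_i)$ and $\partial X+[a,X]$. If $\partial+\ad a$ is
replaced by $\ad p_{-1}$, this map is bijective. Indeed,
$\cg=\fv\oplus[p_{-1},\cg]$, and $\ker(\ad p_{-1})$ is dual to $\fv$. The
omitted terms are strictly triangular for the principal grading, so the
original map is bijective as well.
\end{proof}

\ssec{The Hamiltonian structure on $\CO$}

Apply the lemma to $a=\sa$, $N=\fz[\la]$ and $\partial=T+\la$. For
$z\in\fz$, let $X^z_\la$ be the solution with
$$(X^z_\la,p_i)=\sum_k(-\la-T)^k\frac{\partial z}{\partial(T^kv_i)}.$$
In the Drinfeld--Sokolov reduction \cite{DS}, a Hamiltonian acts by the
infinitesimal gauge transformation that extends its variational
derivative and preserves the canonical form. Thus, for a suitable
normalization of $(\ ,\ )$, the bracket of $\fz$ is
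\begin{equation} \label{DS}
\{z_\la\sa\}=(T+\la)X^z_\la+[\sa,X^z_\la].
\end{equation}

\begin{propconstr} \label{ham on O}
There is a unique Hamiltonian structure on $\CO$ that commutes with
$\cG$. It is given by $D^z_\la\sg=-X^z_\la\sg$.
\end{propconstr}

\begin{proof}
This formula and (H1) define a $\cG$-invariant derivation
$\CO\to\CO[\la]$. The relation $D^z_\la T\sg=(T+\la)D^z_\la\sg$ is
equivalent to \eqref{DS}, so $D^z_\la$ is a conformal derivation.

Let $D:\CO\to\CO[\la]$ be an invariant derivation that vanishes on $\fz$
and satisfies $DT=(T+\la)D$. Then $D\sg=X\sg$, where
$X\in\cg\otimes\fz[\la]$ and $(T+\la+\ad\sa)X=0$. The top coefficient in
$\la$ shows that $X=0$. The same argument applies to $\CO[\la,\mu]$, with
$\la+\mu$ in place of $\la$.

This proves uniqueness. It also proves (H2) and (H3), since these
identities hold on $\fz$, and the difference of their two sides is a
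derivation of the above kind.
\end{proof}

Extend the grading of $\fz$ to $\CO$, by letting $c$ act on $\sg$ as left
multiplication by $c^{\check\rho}$ (half-integral degrees are allowed).
Then $T$ has degree $1$. By uniqueness, $D^{v_i}_n$ has degree $d_i-n$
on $\CO$.

Let $\fd$ be the Lie algebra of all $\cG$-invariant derivations of the
commutative algebra $\CO$.

\begin{lem} \label{frame}
Every $\xi\in\fd$ can be written uniquely as a possibly infinite sum
$\sum_{i,n}c_{i,n}D^{v_i}_n$ with $c_{i,n}\in\fz$.
\end{lem}

\begin{proof}
Put $\sg(t)=e^{tT}\sg$ and $\sa(t)=e^{tT}\sa$, so that
$\partial_t\sg(t)=-\sa(t)\sg(t)$. Define $X_\xi\in\cg\otimes\fz[[t]]$ by
$\xi\sg(t)=-X_\xi\,\sg(t)$. Then
$$\partial_tX_\xi+[\sa(t),X_\xi]=\xi\sa(t)\in\fv\otimes\fz[[t]].$$
The derivation $\xi$ is determined by $X_\xi(0)$ and $\xi\sa(t)$, and
these can be prescribed arbitrarily. The same data determine a unique
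solution of the displayed equation. By Lemma~\ref{gauge}, the map
$\xi\mapsto((X_\xi,p_j))_j$ is therefore an isomorphism
$\fd\simeq\fz[[t]]^\ell$.

For $\xi=D^{v_i}_\la$ we have $X_\xi=e^{t(T+\la)}X^{v_i}_\la$, and so
$(X_\xi,p_j)=\delta_{ij}e^{t\la}$. Hence $\sum c_{i,n}D^{v_i}_n$
corresponds to $(\sum_nc_{i,n}t^n)_i$.
\end{proof}

\ssec{Proof of Theorem \ref{descent}}

Let $\xi=\sum c_{i,n}D^{v_i}_n\in\fd$ act on $\CB$ by the same sum, which
is finite on each vector. By (H1) we have $\xi(zb)=\xi(z)b+z\,\xi(b)$.

Axiom (H2) expresses each $D^z_n$ as a sum of this form, in which only
the $D^{v_i}_m$ with $m\geq n-m_0$ occur, with $m_0$ depending on $z$.
Together with (H1) and (H3), this expresses the commutator of two such
sums as a third one. The coefficients are given by the same formula for
$\CB$ as for $\CO$. We therefore obtain an action of the Lie algebra
$\fd$ on $\CB$. Homogeneous elements of $\fd$ act by operators of the same
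degree.

Since $\CO=\fz\otimes\BC[\cG]$, the Lie algebra $\fd$ contains the partial
derivatives $\partial/\partial(T^kv_i)$ and the Lie algebra $\cg$ of left
translations. These two families commute, and every element of $\fd$ is
a (possibly infinite) $\fz$-linear combination of them.

The operator $\partial/\partial(T^kv_i)$ has degree $-(d_i+1+k)$. Thus
each vector of $\CB$ is killed by all but finitely many monomials in the
partial derivatives. Let $\CB_0$ be their common kernel. By the usual
description of such modules over a Weyl algebra,
$$\CB=\fz\otimes\CB_0,\qquad M=\fz\otimes(M\cap\CB_0)$$
for every stable submodule $M$. If $M$ has finite rank, then
$M\cap\CB_0$ is a finite-dimensional $\cg$-module. As $\CB$ is locally
finite and $\cG$ is simply-connected, $\CB_0$ is an algebraic
representation of $\cG$.

Now consider the vertex algebra $\wt\CB=\CB\otimes_\fz\CO$. By (H1), the
operators $D^z_\la\otimes1+1\otimes D^z_\la$ are well defined on it, and
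they are conformal derivations. Let $A$ be their common kernel. It is a
vertex subalgebra, preserved by the action of $\cG$ on $\CO$. It is also
the space of $\fd$-invariants, so
$$A=(\CB_0\otimes\BC[\cG])^{\cg}.$$

Since $\CB_0$ is algebraic, the multiplication map
$A\otimes\BC[\cG]\to\CB_0\otimes\BC[\cG]$ is bijective. Hence so is
$A\otimes\CO\to\wt\CB$. The latter map is $\cG$-equivariant, and it is a
homomorphism of vertex algebras because $\CO$ is central. Taking
$\cG$-invariants gives $(A\otimes\CO)^{\cG}\simeq\CB$. If $b\in\CB$ is
killed by all $D^z_n$, then $b\otimes1\in A^{\cG}$. \qed

\section{Liftings of the center} \label{sect lift}

We now explain how to put a Hamiltonian structure on $\BV\otimes\CF$, and
how to check that it is locally finite.

\ssec{The definition} \label{def lifting}

We grade $\CF$ by $L_0+\nu_{(0)}$, where $\nu\in Q\otimes\BQ$ commutes with
the currents of $\fg$. This grading is bounded below. We refer to it,
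and to the total grading of $\BV\otimes\CF$, as the {\it weight}. In the
simply-laced case $\nu=0$; in the other cases $\nu$ is chosen in Part II.

A {\it lifting of the center} is a graded vertex
$\BC[[\eps]]$-subalgebra $\CW\subset\BV_\eps\otimes V_Q$, commuting with
the diagonal currents, such that:

\smallskip

\noindent(L1) the image of $\CW$ in $\BV\otimes V_Q$ is $\fz$;

\smallskip

\noindent(L2) if $\eps c\in\CW$, then $c\bmod\eps$ belongs to $\fz$;

\smallskip

\noindent(L3) $\eps^{-1}w_{(n)}w'\in\CW$ for $w,w'\in\CW$ and $n\geq0$.

\begin{propconstr} \label{lifting gives ham}
A lifting of the center defines a Hamiltonian structure on
$\BV\otimes\CF$. It kills the diagonal currents and $V_{Q'}$, and
$D^{v_i}_n$ has degree $d_i-n$.
\end{propconstr}

\begin{proof}
Let $\tilde z\in\CW$ reduce to $z\in\fz$. For $n\geq0$ the operator
$\tilde z_{(n)}$ on $\BV_\eps\otimes\CF$ is divisible by $\eps$, since $z$
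is central. Put
$$D^z_n=\eps^{-1}\tilde z_{(n)}\bmod\eps.$$
This is a conformal derivation, and by (L2) it does not depend on the
choice of $\tilde z$.

The bracket $\eps^{-1}[\hat z_\la\hat w]\bmod\eps$ does not change when a
multiple of $\eps$ in $\BV_\eps\otimes\CF$ is added to $\hat z$ or
$\hat w$. This gives (H1). The first part of (H2) is clear. The second
follows from
$$(\tilde z\tilde w)_{(n)}=\sum_{j\geq0}\tilde z_{(-1-j)}\tilde w_{(n+j)}
+\sum_{j\geq0}\tilde w_{(n-1-j)}\tilde z_{(j)},$$
since the terms with $j<n$ in the second sum are divisible by $\eps^2$.
Finally, (H3) follows from (L3) and the commutator formula.
\end{proof}

The operators $D^z_n$ act on $\BV\otimes L$ for every $V_Q$-module $L$.
We call $\CW$ {\it locally finite} if each $\BV\otimes L_b$ is locally
finite. By Theorem~\ref{descent} and \eqref{sectors},
Theorem~\ref{main vertex} is a consequence of the following.

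\begin{thm} \label{existence}
There exists a locally finite lifting of the center.
\end{thm}

We need two tools. The first one shows that commutants are flat in
$\eps$.

\begin{lem} \label{sugawara}
Let $\fs$ be a simple Lie algebra or $\osp(1|2n)$. Let $M$ be a graded
$\widehat\fs$-module over $\BC$ or $\BC[[\eps]]$, bounded below, with
components that are free of finite rank. Assume that its level $k$ is
such that $k+h^\vee_\fs$ reduces to a positive rational number modulo
$\eps$.

\smallskip

\noindent{\em(1)} $M^{\fs[t]}$ is a functorial direct summand of $M$, whose
formation commutes with reduction modulo $\eps$.

\smallskip

\noindent{\em(2)} Over $\BC$, the natural map
$M^{\fs[t]}\to(M/t^{-1}\fs[t^{-1}]M)^\fs$ is bijective.
\end{lem}

\begin{proof}
Finite-dimensional $\fs$-modules are completely reducible, and the
Casimir operator is a positive rational number on each non-trivial
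simple one. Decompose $M=\bigoplus_aM^{[a]}$ according to the generalized
eigenvalues, modulo $\eps$, of the Sugawara operator $L_0$. The subspace
$\fs\otimes t^m$ maps $M^{[a]}$ to $M^{[a-m]}$.

Suppose first that we are over $\BC$. On vectors killed by $t\fs[t]$,
and on the quotient in (2), $L_0$ acts as a positive multiple of the
Casimir operator. Any non-zero vector can be taken by positive modes to
a non-zero vector killed by $t\fs[t]$. So only $a\geq0$ occur. It follows
that $M^{[0]}=M^{\fs[t]}$, and (2) follows as well.

Over $\BC[[\eps]]$ we again have $M^{[a]}=0$ for $a<0$, so $t\fs[t]$ kills
$M^{[0]}$. The action of $\fs$ on $M^{[0]}$ is trivial modulo $\eps$, and
hence trivial, because $\fs=[\fs,\fs]$. Thus $M^{[0]}=M^{\fs[t]}$.
\end{proof}

\ssec{Symbols} \label{symbols}

The second tool is the PBW filtration. Its associated graded
$S=\gr\BV$ is the ring of functions on $\fg[[t]]$. Let $\Sigma\subset\fg$
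be the Kostant slice. We use the following known facts (see \cite{BD},
Sect.~2.4, \cite{F} and \cite{EF}):

\begin{itemize}
\item $\bz:=\gr\fz$ equals $S^{\fg[t]}$;
\item restriction identifies $\bz$ with the ring of functions on
$\Sigma[[t]]$;
\item $S$ is a free $\bz$-module with a homogeneous basis.
\end{itemize}

Call $J\in\fh[[t]]$ {\it generic} if $J(0)$ is regular. Every element of
$\fg[[t]]$ with regular semisimple constant term is $G[[t]]$-conjugate to
a generic element, and also to an element of $\Sigma[[t]]$.

Let $X$ be an algebraic representation of $G_{sc}[[t]]$ with an invariant
grading, which we call the {\it auxiliary} grading. It will be trivial
except in Sect.~\ref{sect C}. Filter $\BV\otimes X$ by the sum of the PBW
degree and the auxiliary degree. The symbol of a vector is then a
polynomial map $\fg[[t]]\to X$.

For a $\fg[t]$-invariant vector this map is equivariant. It is thus
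determined by its restriction to $\Sigma[[t]]$, or by its values at
generic $J$, and these values lie in $X^{\fh[t]}$.

\begin{lem} \label{rank}
Let $H\subset(\BV\otimes X)^{\fg[t]}$ be a $\fz$-submodule. For generic
$J$, let $H(J)\subset X^{\fh[t]}$ be the span of the values at $J$ of the
symbols of elements of $H$.

\smallskip

\noindent{\em(1)} If $\dim H(J)$ is bounded, then $H$ has finite rank.

\smallskip

\noindent{\em(2)} Let $1\in X$ be an invariant vector of auxiliary degree
$0$. If $\fz\otimes1\subset H$ and $H(J)\subset\BC\cdot1$ for all generic
$J$, then $H=\fz\otimes1$.
\end{lem}

\begin{proof}
(1) Let $r$ be the bound. Any $r+1$ elements of $\gr H$ are pointwise
linearly dependent on a dense open subset of $\Sigma[[t]]$. Hence they
are dependent over $\bz$, and $\gr H$ has finite rank.

Lift a homogeneous basis of $S$ over $\bz$ to $\BV$. This identifies
$\BV\otimes X$, as a filtered $\fz$-module, with $\fz\otimes Y$ for a graded
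vector space $Y$. A submodule of finite rank in $\bz\otimes Y$ lies in
$\bz\otimes Y'$ for some finite-dimensional graded subspace $Y'$. Choose
such a $Y'$ for $\gr H$, and a graded projection $Y\to Y'$. The resulting
$\fz$-linear map $H\to\fz\otimes Y'$ is injective on symbols, and hence
injective.

(2) The symbol of an element of $H$ takes values in $\BC\cdot1$ on a dense
set, so it lies in $\bz\otimes1$. In particular its degree is a
non-negative integer. Subtract an element of $\fz\otimes1$ with the same
symbol and use induction on the degree.
\end{proof}

Call an $\fh[t]$-module {\it multiplicity-free} if it is a direct sum of
Fock modules, with distinct highest weights, over a non-degenerate
Heisenberg extension of $\fh\ppart$.

\begin{prop} \label{finiteness}
Let $\CW$ be a lifting of the center and $L$ a $V_Q$-module with an
auxiliary grading. Let $N\subset\BV\otimes L$ be a stable $\fz$-submodule
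preserved by $\fg[t]$. Assume that there is a number $d$ with the
following property. For each generic $J$, the values at $J$ of the
symbols of elements of $N$ lie in an $\fh[t]$-submodule of $L$ isomorphic
to $X_1\otimes X_2$, where $\dim X_1\leq d$ and $X_2$ is
multiplicity-free. Then $N$ is locally finite.
\end{prop}

\begin{proof}
Every vector of $N$ lies in a finite-dimensional $\fg[t]$-submodule $E$.
Put
$$H=\Hom_{\fg[t]}(E,N)\subset(\BV\otimes L\otimes E^*)^{\fg[t]}.$$
Then $H(J)$ is contained in $\Hom_{\fh[t]}(E\otimes X_1^*,X_2)$.

Choose a linear functional on $X_2$ that is non-zero on each highest
weight vector. Every non-zero $\fh[t]$-submodule of $X_2$ contains such a
vector. Therefore composition with the functional embeds the last space
into $E^*\otimes X_1$.

By Lemma~\ref{rank}(1), $H$ has finite rank. The image of $H\otimes E\to N$
contains $E$ and has finite rank. It is stable, since the $D^z_n$ commute
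with $\fg[t]$.
\end{proof}

\ssec{Proof of Theorem \ref{existence} in the simply-laced case}

Take $\CW=(\BV_\eps\otimes V_Q)^{\fg[t]}$, the commutant of the diagonal
currents. Their level is $-h^\vee+1+\eps$, so Lemma~\ref{sugawara}(1)
gives
$$\CW/\eps\CW=(\BV\otimes V_Q)^{\fg[t]}.$$
The only $\fh[t]$-invariants in $V_Q$ are the multiples of the vacuum. By
Lemma~\ref{rank}(2) the right-hand side is $\fz$, which proves (L1). Since
$\eps c\in\CW$ implies $c\in\CW$, conditions (L2) and (L3) follow.

Each $L_b$ is the sum of the Fock modules with highest weights in a coset
of $Q$, so it is multiplicity-free. Proposition~\ref{finiteness} applies
to $N=\BV\otimes L_b$, with $X_1=\BC$. \qed

\medskip

This completes the proof of Theorems \ref{main} and \ref{main vertex} in
types $A$, $D$ and $E$.

\medskip

\noindent{\it Remark.} If $\fg$ is not simply-laced, its integrable
modules of level one are not multiplicity-free. The commutant of the
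diagonal currents is still flat in $\eps$, but its reduction is larger
than $\fz$, and one has to find $\CW$ inside it. This is done in Part II
for types $B$ and $C$. For $F_4$ and $G_2$ one can take $Q=\Lambda=E_8$.
The preceding arguments would then prove Theorem~\ref{main} as soon as a
locally finite lifting is found, but we have not constructed one.

\bigskip

\bigskip

\centerline{\bf {\large Part II: Types $B$ and $C$}}

\bigskip

In this part $\fg$ has rank $n\geq2$ and $Q=D_{2n}$. Thus $V_Q$ is the
even part of the vertex superalgebra $\CE$ of $4n$ free fermions.

By a {\it spin module} for an even number of fermions we mean either
their vacuum module or their simple parity-twisted module. The modes are
indexed by $\BZ$ and by $\BZ+\frac12$, respectively. The four modules
$L_b$ are the even and odd parts of the two spin modules of $\CE$. We use
three standard facts.

\begin{itemize}
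\item If the fermions are split into two orthogonal sets of even size, a
spin module is the tensor product of the corresponding spin modules.
\item In a spin module, the common kernel of all fermion modes of index
$\geq r$ is finite-dimensional.
\item If $2n$ fermions have $\fh$-weights $\pm e_1,\dots,\pm e_n$, where the
$e_i$ form a basis of $\fh^*$, then their spin modules are
multiplicity-free. This is the boson-fermion correspondence.
\end{itemize}

\section{The symplectic case} \label{sect C}

Here $\CW$ will again be a commutant, but of a larger affine algebra.

\ssec{Odd currents}

Let $\fg=\mathfrak{sp}(U)$, where $(U,\omega)$ is symplectic of dimension
$2n$. The algebra $\CE$ is generated by $b(u),c(u)$, $u\in U$, with
$[b(u)_\la c(u')]=\omega(u,u')$. Give $b$ and $c$ the {\it charges} $-1$
and $1$. Choose $\nu$ so that they have weights $1$ and $0$. The diagonal
currents in $\BV_\eps\otimes\CE$ have level $-n+\eps$.

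Let $\fs=\osp(1|2n)=\fg\oplus U$.

\begin{propconstr} \label{odd currents}
The diagonal currents extend to currents of $\fs$, of weight one, in
$\BV_\eps\otimes\CE$.
\end{propconstr}

\begin{proof}
We start with the usual free fermion realization of $\ft=\osp(2|2n)$
(compare \cite{QS}). Write $\ft=\ft_{-1}\oplus\ft_0\oplus\ft_1$, where
$\ft_{-1}=U$, $\ft_0=\fg\oplus\BC\zeta$ and $\zeta$ is the grading element.
Let $\kappa$ be the invariant form on $\ft$ whose restriction to $\fg$ is
the diagonal level.

Let $\pi$ be the Heisenberg vertex algebra on one generator $\sh$. Define
$\rho:\ft_{\leq0}\to\BV_\eps\otimes\CE\otimes\pi$ by sending $\fg$ to the
diagonal currents, $u$ to $b(u)$, and $\zeta$ to the sum of $\sh$ and the
charge current. We choose the level of $\pi$ so that
\begin{equation} \label{affine rel}
[\rho(x)_\la\rho(y)]=\rho([x,y])+\kappa(x,y)\la
\end{equation}
holds for $x=y=\zeta$. It then holds for all $x,y\in\ft_{\leq0}$.

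The operators $b(u)_{(m)}$, $m\geq0$, act as the partial derivatives in
the odd variables $T^mc$. Hence no non-zero element of positive charge is
killed by all of them.

For $y\in\ft_1$, the relations \eqref{affine rel} with $x\in\ft_{-1}$
prescribe all partial derivatives of an element $\rho(y)$ of weight one
and charge one. They are compatible, since $[u,[u',y]]+[u',[u,y]]=0$. So
$\rho(y)$ exists and is unique.

For $x\in\ft_0$ and $y\in\ft_1$, the difference of the two sides of
\eqref{affine rel} has positive charge. By the Jacobi identity and the
cases already known, it is killed by all $b(u)_{(m)}$, so it vanishes. The
same argument then applies to $x,y\in\ft_1$.

We now restrict $\rho$ to $\fs\subset\ft$ and remove $\sh$. Let $\CR$ be the
component of weight zero, which is the exterior algebra on the $c(u)$
over $\BC[[\eps]]$. The operators $\rho(x)_{(0)}$ make it an $\fs$-module.
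Write
$$\rho(x)=\rho'(x)+\alpha(x)\sh,\qquad
\rho'(x)\in\BV_\eps\otimes\CE,\quad\alpha(x)\in\CR.$$
The coefficient of $\sh$ in \eqref{affine rel} shows that $\alpha$ is a
$1$-cocycle. We have $H^1(\fs,\CR)=0$, by complete reducibility and
Nakayama's lemma. Thus $\alpha(x)=\rho(x)_{(0)}\phi$ for an even
$\phi\in\CR$ without constant term.

The derivation $\delta=(\phi\sh)_{(0)}$ preserves the weight and raises the
charge, so it is locally nilpotent. For $y\in\BV_\eps\otimes\CE$ of weight
one and $f\in\CR$ we have
$$\delta y=-(y_{(0)}\phi)\sh,\qquad\delta(f\sh)\in\CR\cdot T\phi,\qquad
\delta^2(f\sh)=0.$$
Therefore $e^\delta\rho(x)$ does not involve $\sh$. For $x\in\fg$ it equals
$\rho(x)$, since $\alpha(x)=0$. The elements $e^\delta\rho(x)$ are the
required currents.
\end{proof}

\ssec{Their symbols} \label{symbols C}

Denote the odd currents by $\psi(u)$, and reduce modulo $\eps$. As the
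auxiliary grading on a spin module $L$ of $\CE$ we take $-\frac12$ times
the charge.

An odd element of $\BV\otimes\CE$ of weight one has filtration degree at
most $\frac12$. By $\fg$-equivariance, the component of $\psi(u)$ of degree
$\frac12$ is
$$J\mapsto\beta_1b(u)+\beta_2c(J(0)u)$$
for some constants $\beta_1,\beta_2$. Both are non-zero, because the
products $\psi(u)_{(0)}\psi(u')$ span the diagonal currents, which have
degree $1$. Consequently, the modes of $\psi(u)$ act on the values of
symbols at $J$ as the modes of the field
\begin{equation} \label{symbol of psi}
\beta_1b(u)(t)+\beta_2c(J(t)u)(t).
\end{equation}

Let $J$ be generic. It acts on a weight basis $u_{\pm i}$ of $U$ by
invertible power series $\pm a_i(t)$. Multiply the fields $b(u_{\pm i})$
by $a_i^{1/2}$ and the fields $c(u_{\pm i})$ by $a_i^{-1/2}$. This
substitution is induced by an automorphism of $L$ that commutes with
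$\fh[t]$, and that fixes the vacuum if $L=\CE$. Up to an invertible power
series, it takes \eqref{symbol of psi} to
$$\beta_1b(u_{\pm i})\pm\beta_2c(u_{\pm i}).$$

These $2n$ fermions span a non-degenerate subspace. Both this subspace and
its orthogonal complement have the weights $\pm e_i$. Let
$L=L^+\otimes L^-$ be the corresponding decomposition. We conclude that
the common kernel of the modes of \eqref{symbol of psi} of index $\geq r$
is isomorphic, as an $\fh[t]$-module, to
\begin{equation} \label{kernel C}
L^+_r\otimes L^-.
\end{equation}
Here $L^+_r$ is finite-dimensional and independent of $J$, and $L^-$ is
multiplicity-free. If $L=\CE$ and $r=0$, then $L^+_r$ is the vacuum line.

\ssec{Proof of Theorem \ref{existence} in type $C$}

Take $\CW=(\BV_\eps\otimes\CE)^{\fs[t]}$. Since $h^\vee_\fs=n+\frac12$, we
have $k+h^\vee_\fs=\frac12+\eps$. Lemma~\ref{sugawara}(1) gives
$\CW/\eps\CW=(\BV\otimes\CE)^{\fs[t]}$.

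For $L=\CE$ and $r=0$, the only $\fh[t]$-invariants in \eqref{kernel C} are
the multiples of the vacuum. By Lemma~\ref{rank}(2), $\CW/\eps\CW=\fz$. In
particular $\CW$ is even, and as in the simply-laced case it is a lifting
of the center.

Let $L$ be a spin module, and let $N_r\subset\BV\otimes L$ be the common
kernel of the modes $\psi(u)_{(j)}$, $j\geq r$. These subspaces exhaust
$\BV\otimes L$. They are preserved by $\fz$ and $\fg[t]$, and they are
stable because $\CW$ commutes with $\psi(u)$. By \eqref{kernel C} and
Proposition~\ref{finiteness}, each $N_r$ is locally finite. \qed

\section{The orthogonal case} \label{sect B}

Here we first compute the commutant of the diagonal currents. We then cut
out $\CW$ by asking that the derivations preserve a certain space of
generators of this commutant.

\ssec{The commutant}

Let $\fg=\mathfrak{so}(U)$, $\dim U=2n+1$. Then $\CE=\CE_U\otimes\CE_{U'}$,
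where $\dim U'=2n-1$ and $\fg$ acts trivially on $U'$. The fermions
$\psi(u)$, $u\in U$, have weight $\frac12$. The weights in $U'$ will be
chosen below. Put
$$C'_\eps=(\BV_\eps\otimes\CE_U)^{\fg[t]},\qquad
C'=(\BV\otimes\CE_U)^{\fg[t]}.$$
By Lemma~\ref{sugawara}(1), $C'=C'_\eps/\eps C'_\eps$.

\begin{prop} \label{commutant B}
There is an odd element $\Gamma\in C'$ of weight $n+\frac12$ such that:

\smallskip

\noindent{\em(1)} The monomials
$\Gamma_I=\Gamma_{(-i_1)}\cdots\Gamma_{(-i_r)}1$, where
$i_1>\dots>i_r\geq1$ and $r\geq0$, form a basis of $C'$ over $\fz$.

\smallskip

\noindent{\em(2)} $[\Gamma_\la\Gamma]$ lies in $\fz[\la]$. It has degree $2n$
in $\la$, and its leading coefficient is a non-zero constant.
\end{prop}

\begin{proof}
(1) Let $\on{Pf}:\fg\to U$ be the equivariant map of degree $n$ given by
the maximal sub-Pfaffians. For regular $x$, the vector $\on{Pf}(x)$ is
non-zero and spans $\ker x$. The map $J\mapsto\psi(\on{Pf}J(0))$ is an
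invariant element $\overline\Gamma$ of the vertex superalgebra
$S\otimes\CE_U$. We claim that the monomials $\overline\Gamma_I$ form a
basis of $(S\otimes\CE_U)^{\fg[t]}$ over $\bz$.

The component of $\overline\Gamma_I(J)$ of top weight in $\CE_U$ is the
corresponding monomial in the modes of $\psi(\on{Pf}J(0))$. So these
vectors are linearly independent at every point of $\Sigma[[t]]$.

For generic $J$ they span the subalgebra generated by the fermion of
$\fh$-weight zero, which is $\CE_U^{\fh[t]}$. More precisely, those of top
weight $\leq m$ span its part of weight $\leq m$. An invariant map takes
values of bounded weight. Its restriction to $\Sigma[[t]]$ therefore lies,
over a dense open set and hence everywhere, in the subbundle spanned by
finitely many $\overline\Gamma_I$. Its coefficients are then regular
functions on $\Sigma[[t]]$, and the claim follows.

Since $\BV$ is free of rank one over $U(t^{-1}\fg[t^{-1}])$,
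Lemma~\ref{sugawara}(2) identifies $C'$ with $\CE_U^\fg$ as a graded
superspace. The latter contains $\Lambda^{2n+1}U$ in weight $n+\frac12$.
So $C'$ contains an odd element $\Gamma\neq0$ of that weight. By the claim,
its symbol is a multiple of $\overline\Gamma$, and (1) follows.

(2) For $j\geq0$ the element $\Gamma_{(j)}\Gamma$ is even, of weight $2n-j$.
By (1) it lies in $\fz$. It remains to show that the constant
$\Gamma_{(2n)}\Gamma$ is non-zero.

Let $\fz_+\subset\fz$ be the augmentation ideal. The vertex algebra
$\BV/\fz_+\BV$ is simple (\cite{FG1}, Theorem~6.3), and so is its tensor
product with $\CE_U$. By Lemma~\ref{sugawara}(1), the $\fg[t]$-invariants
of this tensor product are $C'/\fz_+C'$, and the image of $\Gamma$ there is
non-zero.

The ideal generated by $\Gamma$ is spanned by the vectors
$T^j\Gamma_{(m)}a$. Hence $1=\sum_m\Gamma_{(m)}a_m$ for some $a_m$. The modes
of $\Gamma$ commute with the projection onto the invariants, so we may
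take $a_m\in C'/\fz_+C'$.

If $\Gamma_{(2n)}\Gamma=0$, all modes of $\Gamma$ anticommute modulo $\fz_+$.
Then $\Gamma_{(m)}a_m$ vanishes for $m\geq0$, and has only components of
positive weight for $m<0$. This is a contradiction.
\end{proof}

\ssec{Reduction to first order}

Put $C_\eps=C'_\eps\otimes\CE_{U'}$ and $C=C'\otimes\CE_{U'}$. Let
$M\subset C$ be the smallest $\fz$-submodule that is preserved by $T$ and
contains $\Gamma$ and the fermions of $U'$. Filter $C$ by the number of
factors from $M$. By Proposition~\ref{commutant B}, the associated graded
is the exterior algebra of $M$ over $\fz$.

The purpose of the additional fermions is to replace the operator
$[\Gamma_\la\Gamma]$ of order $2n$ by a system of first order.

\begin{lem} \label{first order}
For a suitable choice of $\nu\in\mathfrak{so}(U')$, there exist
homogeneous elements $\eta_1,\dots,\eta_{2n}\in M$ such that the
$T^k\eta_a$ form a basis of $M$ over $\fz$, and
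$$[\eta_a{}_\la\eta_b]=\omega_{ab}\la+q_{ab}.$$
Here $\omega$ is a constant invertible skew-symmetric matrix, and
$q_{ab}\in\fz$.
\end{lem}

\begin{proof}
Given odd elements $\eta_a$ with brackets in $\fz[\la]$, take differential
indeterminates $x_a$ over $\fz$ and put $\eta(x)=\sum x_a\eta_a$. The
brackets are determined by the quadratic form $\eta(x)_{(0)}\eta(x)$,
taken modulo total derivatives. An invertible linear differential
substitution in the $x_a$ amounts to the adjoint substitution in the
$\eta_a$.

After rescaling $\Gamma$ and choosing a basis of $U'$, the form attached to
$\Gamma$ and $U'$ is
$$(T^nx)^2+\sum_{j=0}^{n-1}u_j(T^jx)^2+w^2+\sum_{j=1}^{n-1}s_jy_j,
\qquad u_j\in\fz.$$
Here $x$ is dual to $\Gamma$, and $w,s_j,y_j$ are dual to the basis of $U'$.

Put $x_0=x$ and $x_j=Tx_{j-1}+y_j$ for $1\leq j\leq n-1$. Replace $T^jx$ by
$x_j$ for $j<n$, and $T^nx$ by $Tx_{n-1}$. Modulo total derivatives, the
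error has the form $\sum y_jl_j$, where the $l_j$ are linear differential
expressions in $x$ and the $y_k$. Put $s'_j=s_j+l_j$, and define $s'_n$ by
$w=\sqrt{-1}\,(Tx_{n-1}+s'_n)$. The substitution is invertible, and the
form becomes
$$\sum_{j=0}^{n-1}u_jx_j^2+\sum_{j=1}^{n-1}s'_j(x_j-Tx_{j-1})
-2s'_n\,Tx_{n-1}-(s'_n)^2.$$
This form has first order, and its first order part is constant and
non-degenerate.

Finally, choose $\nu$ so that the fermions dual to $w$, $y_j$ and $s_j$ have
weights $\frac12$, $\frac12+n-j$ and $\frac12-n+j$. Then all the
substitutions are homogeneous.
\end{proof}

Let $\CV=\bigoplus_a\fz\,\eta_a$. Let $c\in C$ be even, of filtration
degree $m\geq2$, with symbol $\overline c$. By Wick's formula and
skew-symmetry, $[c_\la\eta_a]$ has degree at most $m-1$, and its component
of that degree is
\begin{equation} \label{master}
\sum_b\bigl(\omega_{ab}(\la+T)-q_{ab}\bigr)E_b,\qquad
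E_b=\sum_k(-\la-T)^k\frac{\partial\overline c}{\partial(T^k\eta_b)}.
\end{equation}

\begin{lem} \label{normalize} \hfill

\smallskip

\noindent{\em(1)} If $c\in C$ is even and $[c_\la\CV]\subset\CV[\la]$, then
$c\in\fz$.

\smallskip

\noindent{\em(2)} Let $D_\la$ be an even conformal derivation of $C$ that
preserves $\fz$ and $M$. Then there is an even $c\in C$ such that
$D_\la-[c_\la\,\cdot\,]$ preserves $\CV$.
\end{lem}

\begin{proof}
(1) Suppose that $c\notin\fz$. Then some $E_b$ is non-zero, as one sees from
its top coefficient in $\la$. Let $k$ be maximal such that a variable
$T^k\eta_a$ occurs in one of the $E_b$. Since $\omega$ is invertible, a
variable $T^{k+1}\eta_a$ occurs in one of the expressions \eqref{master}.
This contradicts the assumption.

(2) Write $D_\la\eta_a=\sum_{k\leq r}\sum_bP^k_{ab}T^k\eta_b$, with
$P^k_{ab}\in\fz[\la]$. It suffices to lower $r$ when $r\geq1$. Compare the
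coefficients of $\mu^{r+1}$ in
$$D_\la[\eta_a{}_\mu\eta_b]=[(D_\la\eta_a)_{\la+\mu}\eta_b]
+[\eta_a{}_\mu D_\la\eta_b].$$
This gives $(P^r\omega)^t=(-1)^rP^r\omega$. Hence the matrix
$B=\omega^{-1}P^r$ satisfies $B^t=(-1)^rB$. Write $B=\sum_j\la^jB^j$ and put
$$c=\frac12\sum_j(-T)^j\sum_{a,b}B^j_{ab}\,\eta_a\,T^{r-1}\eta_b.$$
By \eqref{master}, $[c_\la\eta_a]$ equals $\sum_bP^r_{ab}T^r\eta_b$ plus a
combination of the $T^k\eta_b$ with $k<r$. Subtracting
$[c_\la\,\cdot\,]$ from $D_\la$ therefore lowers $r$.
\end{proof}

\ssec{Proof of Theorem \ref{existence} in type $B$}

Let $w\in C_\eps$ be an even element whose reduction lies in $\fz$. Then
$D^w_n=\eps^{-1}w_{(n)}\bmod\eps$ is a conformal derivation of $C$, and it
acts on $\fz$ by the Poisson bracket. Define $\CW$ to be the set of those
$w$ for which $D^w_\la$ preserves $\CV$.

The computations in the proof of
Proposition-Construction~\ref{lifting gives ham} express the derivations
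attached to $Tw$, $ww'$ and $\eps^{-1}w_{(m)}w'$ through $D^w$ and
$D^{w'}$. Hence $\CW$ is a graded subalgebra satisfying (L3). Condition
(L2) is Lemma~\ref{normalize}(1), since $D^{\eps c}_\la=[c_\la\,\cdot\,]$.

For (L1) it suffices to lift the generators $v_i$, whose weights are at
most $2n$. Choose a homogeneous even lift $w\in C'_\eps$ of $v_i$. The
elements $D^w_m\Gamma\in C'$ are odd, of weight at most $3n-\frac12$. By
Proposition~\ref{commutant B}(1) they are linear in the derivatives of
$\Gamma$. Moreover, $D^w$ kills $\CE_{U'}$. So $D^w$ preserves $M$.

Let $c$ be given by Lemma~\ref{normalize}(2), and let $\tilde c\in C_\eps$
be an even lift of $c$. Then $w-\eps\tilde c$ belongs to $\CW$. Thus $\CW$ is
a lifting of the center.

It remains to prove local finiteness. Let $L$ be a spin module of $\CE$.
Let $N_r\subset\BV\otimes L$ be the common kernel of the modes $\eta_{(j)}$,
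for $\eta\in\CV$ and $j\geq r$. Since
$(z\eta)_{(j)}=\sum_{k\geq0}(T^{(k)}z)\eta_{(j+k)}$, it is enough to impose
this condition for $\eta=\eta_a$. Hence the $N_r$ exhaust $\BV\otimes L$.

Each $N_r$ is preserved by $\fz$ and $\fg[t]$. It is stable, because
$$[D^z_m,\eta_{(j)}]=\sum_{k\leq m}\binom mk(D^z_k\eta)_{(j+m-k)}$$
and $D^z_k\eta\in\CV$.

The element $\Gamma$ and the fermions of $U'$ lie in $\sum_kT^k\CV$. So
$N_r$ is killed by their modes of index $\geq r'$, for some $r'$. At a
generic $J$, the field of $\Gamma$ acts on the values of symbols as an
invertible power series times the fermion of $U$ of $\fh$-weight zero.
Thus the values of the symbols of $N_r$ are killed by the modes of index
$\geq r'$ of all $2n$ fermions of $\fh$-weight zero.

The common kernel of these modes is the tensor product of a fixed
finite-dimensional space and the spin module of the remaining $2n$
fermions, which is multiplicity-free. By Proposition~\ref{finiteness},
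$N_r$ is locally finite. \qed

\medskip

This completes the proof of Theorem~\ref{existence}, and with it the proofs
of Theorems \ref{main vertex} and \ref{main}.

\end{document}
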